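\documentclass[12pt]{amsart}
\usepackage{amssymb, enumerate}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}

\title[Friedman's theorem for polynomial automorphisms]{A Friedman theorem for polynomial automorphisms over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Friedman proved that random permutations generate almost Ramanujan graphs, and Bordenave and Collins strengthened this to strong convergence to the regular representation of the free group. We prove both statements for random polynomial automorphisms of bounded degree of affine spaces of growing dimension over a fixed finite field. Each generator is built from three elementary transformations with random quadratic entries, and so has degree at most $8$. The same holds for the action on $k$-tuples of distinct points, for every fixed $k$. The case of degree one, that of random matrices, remains open.
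\end{abstract}

\maketitle

\section{Introduction}

Let $F_r$ be the free group on $a_1,\ldots,a_r$, where $r\geq 2$, and let $\lambda$ be its regular representation. Unitary representations $\pi_n$ of $F_r$ \textit{converge strongly} to $\lambda$ if $\|\pi_n(x)\|\to\|\lambda(x)\|$ for every $x\in\C[F_r]$; see \cite{Magee} for a survey. Bordenave and Collins \cite{BC} established this, in probability, for independent uniform permutations acting on functions of sum zero. The case $x=\sum_i(a_i+a_i^{-1})$ is Friedman's theorem \cite{Friedman}, formerly Alon's conjecture. We consider the following finite field version.

\begin{problem}\label{problem=Main}
Fix a finite field $\F$. Can strong convergence be achieved by permutations that are polynomial automorphisms of $\F^m$ of bounded degree, with $m\to\infty$? Does a random choice achieve it?
\end{problem}

This kind of question has mainly been studied in degree one, for random elements of $\mathrm{GL}(m,\F)$ acting on non-zero vectors. Ernst-West, Puder and Seidel \cite{EPS} developed the theory of word measures for that model, and raised the question of the analog of Friedman's theorem. Eberhard and Jezernik \cite{EJ} proved expansion when $r$ is large in terms of $\#\F$. In higher degree, Caprace and Kassabov \cite{CK} and Bartholdi and Kassabov \cite{BK} obtained expanders from property $(\mathrm{T})$ for groups generated by elementary polynomial automorphisms. These results do not give the optimal gap. Arithmetic constructions give Ramanujan graphs of special valencies with very simple neighbor maps (\cite{Morgenstern}, \cite{VW}), but they do not give control of all of $\C[F_r]$. We know of no earlier solution to Problem~\ref{problem=Main}, for any bound on the degree.

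We answer both parts of Problem~\ref{problem=Main} \textit{in the affirmative}. Let $q=\#\F$, and set
\[
V_n=\F^n,\qquad Q=q^n,\qquad X_n=V_n\times V_n .
\]
For a map $f\colon V_n\to V_n$, define a permutation of $X_n$ by
\[
H_f(u,v)=(v,\,u+f(v)).
\]
It is an elementary transformation followed by the swap of the two coordinates. It is known as a H\'enon map in dynamics and as a Feistel round in cryptography \cite{LR}.

\begin{theorem}[Main Theorem]\label{theorem=Main}
Fix a finite field $\F$ and integers $d,r\geq 2$. For every $n$, let $f_{i,j}\colon V_n\to V_n$, $1\leq i\leq r$, $1\leq j\leq 3$, be independent uniformly random polynomial maps of degree at most $d$. Let $a_i$ act on $X_n$ by
\[
\sigma_i=H_{f_{i,3}}H_{f_{i,2}}H_{f_{i,1}}.
\]
Let $\pi_{n,k}$ be the resulting representation of $F_r$ on the functions of sum zero on the set of $k$-tuples of distinct points of $X_n$. Then the following hold for every $k\geq 1$.
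\begin{enumerate}[$(i)$]
\item For every $x\in\C[F_r]$ and $\varepsilon>0$,
\[
\Prob\bigl(\|\pi_{n,k}(x)\|\geq\|\lambda(x)\|+\varepsilon\bigr)\leq q^{-n+o(n)}.
\]
\item Almost surely, $\pi_{n,k}$ converges strongly to $\lambda$ as $n\to\infty$.
\end{enumerate}
\end{theorem}

No independence between different values of $n$ is needed. For $d=2$, the maps $\sigma_i^{\pm1}$ have degree at most $8$, and they are specified by $O(\log^3\#X_n)$ bits.

\begin{remark}\label{remark=Linear}
We do \textit{not} settle the question of \cite{EPS} on linear maps; see Remark~\ref{remark=WhyQuadratic}. Theorem~\ref{theorem=Main} as stated is false for $d=1$, since affine maps preserve the set of quadruples with $x_1+x_2=x_3+x_4$.
\end{remark}

\begin{corollary}\label{corollary=Graphs}
In the setting of Theorem~$\ref{theorem=Main}$, the following hold almost surely.
\begin{enumerate}[$(1)$]
\item The non-trivial eigenvalues of the $2r$-regular Schreier graph of $\sigma_1,\ldots,\sigma_r$ on $X_n$ have absolute value at most $2\sqrt{2r-1}+o(1)$.
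\item The non-trivial eigenvalues of the $(r+1)$-regular bipartite graph on two copies of $X_n$ defined by $\mathrm{id},\sigma_1,\ldots,\sigma_r$ have absolute value at most $2\sqrt{r}+o(1)$.
\item For all large $n$, the group $\langle\sigma_1,\ldots,\sigma_r\rangle$ contains $\mathrm{Alt}(X_n)$.
\end{enumerate}
\end{corollary}

\begin{proof}[Proof of Corollary~$\ref{corollary=Graphs}$ modulo Theorem~$\ref{theorem=Main}$]
The adjacency operator of the $s$-regular tree has norm $2\sqrt{s-1}$. Hence $\|\lambda(\sum_i(a_i+a_i^{-1}))\|=2\sqrt{2r-1}$ and $\|\lambda(1+\sum_i a_i)\|=2\sqrt r$. The case $k=1$ gives $(1)$ and $(2)$. Since $2\sqrt{2r-1}<2r$, the case $k=6$ shows that the group in $(3)$ is eventually $6$-transitive. By the classification of finite simple groups, a finite $6$-transitive group contains the alternating group; see \cite{Cameron}.
\end{proof}

There are two reasons why the known approaches do not apply directly to this model.
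\begin{enumerate}[$(a)$]
\item The derandomizations in \cite{MOP} and \cite{OW} use permutations that are almost $t$-wise independent, with $t\to\infty$. A permutation of bounded degree is far from that: its iterated differences of a fixed order vanish identically.
\item The polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV} interpolates in $1/N$, where $N$ runs over all large integers. Our sizes form a geometric progression.
\end{enumerate}
Point $(b)$ is handled by the following criterion. Its proof follows the idea of \cite{CGTV}, and of its extension to asymptotic expansions by Magee, Puder and van Handel \cite{MPvH}, but interpolates at only a bounded number of sizes. A \textit{proper power} is an element $v^s$ with $v\in F_r$ and $s\geq2$; this includes the identity.

\begin{theorem}[Strong convergence along a geometric progression]\label{theorem=Criterion}
Let $q\geq2$ and $\alpha\geq1$ be integers. For all large $n$, let $\pi_n$ be a random unitary representation of $F_r$ with $1\leq\dim\pi_n\leq q^{\alpha n}$. Assume that there are functions $\nu_j\colon F_r\to\C$, $j\geq-\alpha$, with the following properties.
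\begin{enumerate}[$(1)$]
\item For every $J\geq1$, there exist $C$ and $n_0$ such that, whenever $n\geq n_0$ and $|w|\leq n^{3/2}$,
\[
\Bigl|\E\Tr\pi_n(w)-\sum_{j=-\alpha}^{J-1}\nu_j(w)q^{-nj}\Bigr|\leq C(1+|w|)^Cq^{-nJ}.
\]
\item For $j\leq0$, the function $\nu_j$ is supported on proper powers, and $|\nu_j(w)|$ is bounded by a polynomial in $|w|$.
\end{enumerate}
Then $(\pi_n)_n$ satisfies assertions $(i)$ and $(ii)$ of Theorem~$\ref{theorem=Main}$.
\end{theorem}

In Section~\ref{section=FixedWord}, we treat a fixed word. In Section~\ref{section=TheProof}, we obtain an expansion that is uniform over words much longer than the dimension $n$. This is the main step, and it reduces Theorem~\ref{theorem=Main} to Theorem~\ref{theorem=Criterion}. The latter is proved in Section~\ref{section=Criterion}, independently of the rest. Section~\ref{section=Remarks} contains some remarks.

We write $[m]=\{1,\ldots,m\}$. The trace $\Tr$ is not normalized, and $|w|$ is the word length. For a family $S$ of vectors, $\langle S\rangle$ is its linear span. Constants may depend on $q,d,r$ and $k$.

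\section{Fixed points of a word that is not a proper power}\label{section=FixedWord}

This section is devoted to the next statement, whose counterpart for uniform permutations is due to Nica \cite{Nica}.

\begin{proposition}\label{proposition=Limit}
If $w\in F_r$ is not a proper power, then $\E\Tr\pi_{n,k}(w)\to0$ as $n\to\infty$.
\end{proposition}

We first turn a word into a recurrence. Let $\Lambda$ be the $\F$-vector space with basis $e_{i,j}$, $i\in[r]$, $j\in[3]$. A \textit{label} is a non-zero vector $\ell=\sum c_{i,j}e_{i,j}$ in $\Lambda$, and we set $f_\ell=\sum c_{i,j}f_{i,j}$.

\begin{lemma}\label{lemma=Labels}
For every $w\neq1$ there are $3\leq L\leq3|w|$ and labels $(\ell_t)_{t\in\Z/L\Z}$, depending only on $w$, with the following properties.
\begin{enumerate}[$(1)$]
\item The permutation $w(\sigma_1,\ldots,\sigma_r)$ is conjugate in $\mathrm{Sym}(X_n)$ to $H_{f_{\ell_L}}\cdots H_{f_{\ell_1}}$.
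\item For every $t$, the label $\ell_t$ is proportional neither to $\ell_{t+1}$ nor to $\ell_{t+2}$.
\item If $w$ is not a proper power, then no non-trivial rotation of $\Z/L\Z$ preserves $(\ell_t)_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $w$ is cyclically reduced. With $\tau(u,v)=(v,u)$, we have
\[
\tau^2=\mathrm{id},\qquad H_f^{-1}=\tau H_{-f}\tau,\qquad H_f\tau H_g=H_{f+g}.
\]
Read the letters of $w$ cyclically, in the order in which they are applied. Replace $a_i$ with $(e_{i,1},e_{i,2},e_{i,3})$ and $a_i^{-1}$ with $(-e_{i,3},-e_{i,2},-e_{i,1})$. Wherever two consecutive letters have opposite exponents, replace the two adjacent labels with their sum. This sum has the form $e_{i,j}-e_{i',j}$, with $j\in\{1,3\}$ and $i\neq i'$. The identities above give $(1)$.

Every label involves a single second index $j$, which we call its level. Adjacent labels have different levels. The two neighbors of a label have different levels too, unless that label is a sum. In that case they are $\pm e_{i,2}$ and $\pm e_{i',2}$ with $i\neq i'$. This proves $(2)$.

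The labels of level $2$ correspond to the letters of $w$. The label $\pm e_{i,2}$ comes from $a_i$ if the next label has level $3$, and from $a_i^{-1}$ otherwise. So a non-trivial rotation that preserves the labels induces a non-trivial rotation that preserves the cyclic word $w$. This proves $(3)$.
\end{proof}

By $(1)$, the fixed points of $w$ in $X_n$ are in bijection with the solutions $(u_t)_{t\in\Z/L\Z}$ in $V_n$ of
\[
u_{t+1}-u_{t-1}=f_{\ell_t}(u_t).\tag{$\ast$}
\]

For a finite dimensional $\F$-vector space $W$, let $\mathcal P(W)$ be the space of polynomial functions $W\to\F$ of degree at most $d$. Let $\delta_u\in\mathcal P(W)^*$ be evaluation at $u\in W$. For $S\subseteq W$, set
\[
\rk(S)=\dim\langle\delta_u:u\in S\rangle .
\]
We will use three elementary facts.
\begin{enumerate}[(A)]
\item A linear map $\phi\colon W\to W'$ induces a linear map $\phi_*\colon\mathcal P(W)^*\to\mathcal P(W')^*$ with $\phi_*\delta_u=\delta_{\phi(u)}$. If $\phi$ is injective, then it has a left inverse, and so $\phi_*$ is injective.
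\item For any labels $\ell_t$ and vectors $u_t$, we have $\dim\langle\ell_t\otimes\delta_{u_t}\rangle\geq\rk(\{u_t\})$.
\item The rule $\ell\otimes\delta_u\mapsto f_\ell(u)$ defines a \textit{uniformly random} linear map $\Lambda\otimes\mathcal P(V_n)^*\to V_n$.
\end{enumerate}

\begin{lemma}\label{lemma=Rank}
Let $S\subseteq W$ and $m=\dim\langle S\rangle$.
\begin{enumerate}[$(1)$]
\item We have $\rk(S)\geq m$, with equality only if $S$ is linearly independent.
\item If $\rk(S)\leq m+j$, then $\#S\leq m+q^{j+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be the span of the vectors $(u,u\otimes u)\in W\oplus(W\otimes W)$, $u\in S$. As $d\geq2$, we have $\dim Y\leq\rk(S)$. The first projection maps $Y$ onto $\langle S\rangle$. Thus $\rk(S)\geq m$, and the kernel of this projection has dimension at most $\rk(S)-m$.

Choose a basis $B\subseteq S$ of $\langle S\rangle$. For $u=\sum_{b\in B}u_bb$ in $S$, the kernel contains $(0,\Theta(u))$, where
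\[
\Theta(u)=u\otimes u-\sum_{b\in B}u_b\,b\otimes b .
\]
As a matrix indexed by $B$, the tensor $\Theta(u)$ has diagonal entries $u_b^2-u_b$ and off-diagonal entries $u_bu_{b'}$. It vanishes only if $u\in B\cup\{0\}$. If its row $b$ is non-zero, then $u_b\neq0$, and $u$ is determined by this row and $u_b$. So $\Theta$ takes each non-zero value at most $q$ times. If $\rk(S)\leq m+j$, we obtain $\#S\leq m+1+q(q^j-1)$, which proves $(2)$.

If $\rk(S)=m$, then $S\subseteq B\cup\{0\}$. Affine functions show that $\rk(B\cup\{0\})=m+1$. Hence $S=B$.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{proposition=Limit}$]
The number $\Tr\pi_{n,k}(w)+1$ counts the arrays $(u_{i,t})$ in $V_n$, indexed by $[k]\times\Z/L\Z$, whose rows are $k$ distinct solutions of $(\ast)$. As in \cite{EPS}, we sort all arrays with distinct rows by their \textit{type}, that is, by the space of linear relations among their entries. The number of types is bounded independently of $n$.

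Fix a type. For an array of this type, let $S$ be the set of its entries, let $m=\dim\langle S\rangle$, and let $R=\dim\langle\ell_t\otimes\delta_{u_{i,t}}\rangle$. Call the array \textit{consistent} if every linear relation among the $\ell_t\otimes\delta_{u_{i,t}}$ also holds among the $u_{i,t+1}-u_{i,t-1}$. By (A), these notions depend only on the type. There are $(1+o(1))Q^m$ arrays of the given type. By (C), each of them solves $(\ast)$ with probability $Q^{-R}$ if it is consistent, and with probability $0$ otherwise. By (B) and Lemma~\ref{lemma=Rank},
\[
R\geq\rk(S)\geq m .
\]
Therefore $\E\Tr\pi_{n,k}(w)+1$ converges to the number of consistent types with $R=m$. The type with no linear relation is one of them. We claim that there is no other.

Take a consistent array with $R=m$. By Lemma~\ref{lemma=Rank}, the set $S$ is linearly independent, and so it suffices to show that all entries are distinct. The $\delta_u$, $u\in S$, are independent and $R=\#S$. It follows that \textit{equal entries carry proportional labels}. In particular, $u_{i,t+1}\neq u_{i,t-1}$ for all $i$ and $t$, by Lemma~\ref{lemma=Labels}$(2)$.

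Suppose that $u_{i,s}=u_{j,t}$, and write $\ell_s=c\ell_t$. Consistency gives
\[
u_{i,s+1}-u_{i,s-1}=c\,(u_{j,t+1}-u_{j,t-1}).
\]
Since $S$ is independent, there is a sign $\eta\in\{1,-1\}$ such that $u_{i,s\pm1}=u_{j,t\pm\eta}$, and $c=\eta$ in $\F$. Apply the same reasoning to the equality $u_{i,s+1}=u_{j,t+\eta}$. The sign is unchanged, because $u_{i,s}=u_{j,t}$. By induction,
\[
u_{i,s+p}=u_{j,t+\eta p}\quad\textrm{and}\quad\ell_{s+p}=\eta\,\ell_{t+\eta p}\qquad\textrm{for all }p\in\Z .
\]
If $\eta=-1$, we may choose $p$ such that $(t-p)-(s+p)$ is $1$ or $2$ modulo $L$. This contradicts Lemma~\ref{lemma=Labels}$(2)$. Thus $\eta=1$, and $s=t$ by Lemma~\ref{lemma=Labels}$(3)$. Then rows $i$ and $j$ coincide, so $i=j$. This proves the claim.
\end{proof}

\section{The proof of Theorem~$\ref{theorem=Main}$}\label{section=TheProof}

What remains is to verify the first hypothesis of Theorem~\ref{theorem=Criterion}.

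\begin{proposition}\label{proposition=Expansion}
Fix $k$. There are functions $\nu_j\colon F_r\to\mathbb R$, $j\geq-2k$, each bounded in absolute value by a polynomial in the word length, such that $(\pi_{n,k})_n$ satisfies hypothesis $(1)$ of Theorem~$\ref{theorem=Criterion}$ with $\alpha=2k$.
\end{proposition}

Let us explain the difficulty. To bound a norm, we need words of length a large multiple of $n$. A trajectory of such a word always satisfies many linear relations, so the sum over types used in Section~\ref{section=FixedWord} cannot be truncated. However, almost none of these relations constrains a \textit{quadratic} map. We will show that, up to an error of order $Q^{-J}$, only relations with a bounded number of terms matter. There are polynomially many of those, and the following notion is designed to exploit this.

\begin{definition}\label{definition=Test}
Let $U$ be a finite dimensional $\F$-vector space. A \textit{test of depth $M$ on $U$} is a deterministic procedure, the same for all $n$, that examines a linear map $\phi\colon U\to V_n$. It asks at most $M$ questions of the form ``is $\phi(z)=0$?'', where each $z\in U$ may depend on the previous answers. It then returns a number $\Phi\in[-1,1]$ that depends only on the answers.
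\end{definition}

\begin{lemma}\label{lemma=Test}
For every test of depth $M$ and every $J\geq0$, there are numbers $c_j$ with $|c_j|\leq(2M)^j$ such that, for all $n\geq1$ and uniformly random $\phi$,
\[
\Bigl|\E\Phi-\sum_{j=0}^{J-1}c_jQ^{-j}\Bigr|\leq(2M/Q)^J.
\]
\end{lemma}

\begin{proof}
We use induction on $J$; the case $J=0$ is trivial. We may assume that the test never asks about the zero vector. Let $z_1,\ldots,z_m$ be the vectors asked about when all answers are negative, and let $c_0$ be the output in that case. Splitting according to the first positive answer, we have
\[
\Phi=c_0+2\sum_{i=1}^m\mathbf 1[\phi(z_i)=0]\,\Phi_i,\qquad
\Phi_i=\frac{\Phi-c_0}{2}\prod_{i'<i}\mathbf 1[\phi(z_{i'})\neq0].
\]
The event $\phi(z_i)=0$ has probability $1/Q$. Conditioned on it, $\phi$ is a uniformly random linear map on $U/\F z_i$, and $\Phi_i$ is the output of a test of depth $M$ on that space. Apply the induction hypothesis to these $m\leq M$ tests.
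\end{proof}

\begin{lemma}[Long quadratic relations are unlikely]\label{lemma=Long}
Let $c,J\geq1$ be integers and $b=\max\{4c,20J\}$. The following holds for all $n$ that are large in terms of $c$ and $J$. Let $S\subseteq W$ satisfy $\#S\leq n^{7/4}$ and $\#S\leq\dim\langle S\rangle+c$. Let $\phi\colon W\to V_n$ be a uniformly random linear map. Then, with probability at least $1-5Q^{-J}$, there is no relation
\[
\sum_{u\in S}\beta_u\,\phi(u)\otimes\phi(u)=0
\]
in which more than $b$ of the coefficients $\beta_u\in\F$ are non-zero.
\end{lemma}

\begin{proof}
Fix $(\beta_u)_u$ with exactly $m>b$ non-zero entries. Regard $\beta=\sum\beta_u\,u\otimes u$ as a linear map $W^*\to W$, and let $R$ be its rank. The support of $(\beta_u)_u$ contains $m-c$ independent vectors, which contribute a tensor of rank $m-c$. The other $c$ terms have rank at most one each. Hence $R\geq m-2c\geq m/2$.

Let $\phi_1,\ldots,\phi_n\in W^*$ be the coordinates of $\phi$. The relation says that $\phi_j(\beta\phi_i)=0$ for all $i,j$. Set $n'=\lfloor n/2\rfloor$ and $\mu=\min\{R,n'\}$. The vectors $\beta\phi_1,\ldots,\beta\phi_{n'}$ are independent uniform samples from a space of dimension $R$. There are at most $q^{s(n'+R)}$ matrices of size $n'\times R$ and rank at most $s$. So these vectors span a space of dimension at most $\mu/4$ with probability at most
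\[
q^{\mu(n'+R)/4-n'R}\leq q^{-n'R/2}.
\]
If the dimension is larger, then $\phi_{n'+1},\ldots,\phi_{2n'}$ all vanish on this space with probability at most $q^{-n'\mu/4}$. Altogether, the relation has probability at most $2q^{-n'\mu/4}$.

If $m\leq2n'$, then $\mu\geq m/2$. For large $n$, these relations have total probability at most
\[
\sum_{m>b}2\bigl(qn^{7/4}q^{-n'/8}\bigr)^m\leq\sum_{m>b}2q^{-nm/20}\leq4Q^{-J}.
\]
If $m>2n'$, then $\mu=n'$. These relations have total probability at most $2q^{\#S-(n')^2/4}$, which is at most $Q^{-J}$ for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition~$\ref{proposition=Expansion}$]
For $w=1$, the trace is a polynomial in $Q$ of degree $2k$. Let $w\neq1$, and take $(\ell_t)_t$ as in Lemma~\ref{lemma=Labels}. Run the recurrence $(\ast)$ for $t=1,\ldots,L$ from $k$ independent uniform starting points $(u_0,u_1)\in X_n$. Write the $k$ trajectories one after another, as a single list $u_1,\ldots,u_T$ with $T=k(L+2)$. After reindexing the labels, there is a set $I\subseteq[T]$ with $\#I=T-2k$ such that $(\ast)$ holds for $t\in I$. The $2k$ entries $u_s$ with $s-1\notin I$ are the coordinates of the starting points.

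Let $\mathcal E$ be the event that the starting points are distinct and that each trajectory ends where it started. Then
\[
\E\Tr\pi_{n,k}(w)=Q^{2k}\,\Prob(\mathcal E)-1 .
\]
Whether $\mathcal E$ occurs is determined by checking $k(k+1)$ linear equations in the $u_s$. Fix $J\geq1$, set $c=q^{J+2k+1}$, and let $b$ be as in Lemma~\ref{lemma=Long}. We will construct a test that almost always detects $\mathcal E$.

\smallskip
\underline{Step 1: exposing the trajectories.}\ We reveal the values of the $f_{i,j}$ only when they are needed, in the manner of \cite{BS}. Let $U$ have basis $\omega_1,\ldots,\omega_T$, and let $\phi\colon U\to V_n$ be a uniformly random linear map. If $s-1\notin I$, put $u_s=\phi(\omega_s)$. For $t\in I$, let $\gamma_t=\ell_t\otimes\delta_{u_t}$. If $\gamma_t=\sum_{s\in I,\,s<t}\kappa_s\gamma_s$ for some scalars $\kappa_s$, put
\[
u_{t+1}=u_{t-1}+\sum_{s\in I,\,s<t}\kappa_s(u_{s+1}-u_{s-1}).\tag{$\#$}
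\]
Otherwise, put $u_{t+1}=\phi(\omega_{t+1})$. By induction, every linear relation among the $\gamma_s$ holds among the $u_{s+1}-u_{s-1}$, so $(\#)$ does not depend on the choice of the $\kappa_s$. By (C), the list $(u_s)_s$ has the required distribution.

\smallskip
\underline{Step 2: the test.}\ The test builds vectors $v_1,\ldots,v_T\in U$ in order. At each moment, let $Z\subseteq\ker\phi$ be the span of the vectors that have so far received a positive answer. A bar denotes the class modulo the current $Z$.

If $s-1\notin I$, the test puts $v_s=\omega_s$. At a time $t\in I$, it first asks about every linear combination of at most $b$ of the vectors $v_1,\ldots,v_t$. It then forms the elements
\[
\overline\gamma_s=\ell_s\otimes\delta_{\overline v_s}\in\Lambda\otimes\mathcal P(U/Z)^*\qquad(s\in I,\ s\leq t).
\]
\begin{itemize}
\item If $\overline\gamma_t=\sum_{s\in I,\,s<t}\kappa_s\overline\gamma_s$, where the $\kappa_s$ are chosen by some fixed rule, it defines $v_{t+1}$ by $(\#)$ with $v$ in place of $u$.
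\item Otherwise, it declares the time $t$ \textit{free} and puts $v_{t+1}=\omega_{t+1}$.
\end{itemize}
Finally, it asks about the $k(k+1)$ equations. It returns $\Phi=1$ if the list $(\phi(v_s))_s$ satisfies the conditions defining $\mathcal E$, and $\Phi=0$ otherwise. Its depth is at most
\[
M=T(qT)^b+k(k+1).
\]

Say that the test \textit{errs} at time $t\in I$ if it declares $t$ free although $\ell_t\otimes\delta_{\phi(v_t)}$ lies in the span of the earlier $\ell_s\otimes\delta_{\phi(v_s)}$. By (A), any relation found in $U/Z$ is also valid in $V_n$. So if the test never errs, then $\phi(v_s)=u_s$ for all $s$, and $\Phi$ is the indicator of $\mathcal E$.

\smallskip
\underline{Step 3: errors are unlikely.}\ Assume that $n$ is large and $|w|\leq n^{3/2}$, so that $T\leq n^{7/4}$. By a \textit{history} we mean an initial segment of a possible sequence of answers. A history is determined by its length and by the positions at which $Z$ grows; at any other position, the answer is positive exactly when the vector already lies in $Z$. Hence there are at most $M^J$ histories that end when $\dim Z$ first reaches $J$, and each has probability at most $Q^{-J}$. Likewise, there are at most $(M+1)^J$ histories with $\dim Z<J$.

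Fix a history with $\dim Z<J$ that ends just after the questions of a time $t\in I$. It determines $Z$ and the set $S=\{\overline v_1,\ldots,\overline v_t\}\subseteq U/Z$. The key point is that $S$ is almost linearly independent. Let $a$ be the number of free times before $t$. Each of them contributes a new basis vector of $U$ to the list $v_1,\ldots,v_t$, and therefore
\[
\dim\langle S\rangle\geq a-(J-1).
\]
On the other hand, the relations found at the times that are not free remain valid when $Z$ grows. Thus the $\overline\gamma_s$ with $s<t$ span a space of dimension at most $a$. By (B), the set $\{\overline v_s:s\in I,\ s<t\}$ has $\rk$ at most $a$. It omits at most $2k+1$ elements of $S$. Consequently,
\[
\rk(S)\leq a+2k+1\leq\dim\langle S\rangle+J+2k .
\]
Lemma~\ref{lemma=Rank} now gives $\#S\leq\dim\langle S\rangle+c$.

Suppose that this history occurs and that the test errs at time $t$. Let $\overline\phi\colon U/Z\to V_n$ be the induced map. Then $\overline\phi_*$ is not injective on $\langle\delta_u:u\in S\rangle$, since otherwise $\mathrm{id}\otimes\overline\phi_*$ could not create a new relation. So there are scalars $\beta_u$ with
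\[
\sum_{u\in S}\beta_u\delta_u\neq0\quad\textrm{and}\quad\sum_{u\in S}\beta_u\delta_{\overline\phi(u)}=0 .
\]
The map $\overline\phi$ is injective on the span of any $b$ elements of $S$, because the test has asked about a representative of every vector in that span. By (A), more than $b$ of the $\beta_u$ must be non-zero. Since $d\geq2$, we also have $\sum\beta_u\,\overline\phi(u)\otimes\overline\phi(u)=0$.

The event under consideration is therefore contained in the event that $Z\subseteq\ker\phi$ and that such a long quadratic relation holds. Conditioned only on $Z\subseteq\ker\phi$, the map $\overline\phi$ is uniform. By Lemma~\ref{lemma=Long}, the probability is at most $5Q^{-J}$. Summing over histories, we obtain
\[
|\Prob(\mathcal E)-\E\Phi|\leq6(M+1)^JQ^{-J}.
\]

Together with Lemma~\ref{lemma=Test}, this gives an expansion of $\Prob(\mathcal E)$ in powers of $1/Q$ up to order $J$. For fixed $J$, the number $M$ is bounded by a polynomial in $|w|$, and hence so are the coefficients and the constant in the error term. The coefficients do not depend on $J$, as one sees by letting $n\to\infty$ with $w$ fixed. It remains to replace $J$ with $J+2k$ and to multiply by $Q^{2k}$.
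\end{proof}

\begin{proof}[Proof of Theorem~$\ref{theorem=Main}$ modulo Theorem~$\ref{theorem=Criterion}$]
Proposition~\ref{proposition=Expansion} provides hypothesis $(1)$ and the polynomial bounds in $(2)$. If $w$ is not a proper power, then $\E\Tr\pi_{n,k}(w)\to0$ by Proposition~\ref{proposition=Limit}. This forces $\nu_j(w)=0$ for all $j\leq0$. So Theorem~\ref{theorem=Criterion} applies.
\end{proof}

\section{Proof of Theorem~$\ref{theorem=Criterion}$}\label{section=Criterion}

We begin with a version of the estimate on proper powers in \cite{CGTV}, and include a proof for completeness. For $y\in\C[F_r]$, let $y(w)$ denote the coefficient of $w$.

\begin{lemma}\label{lemma=Powers}
Let $x\in\C[F_r]$ and $\rho=\|\lambda(x)\|$. There is $C$ such that for all $m\geq1$,
\[
\sum_{w\ \mathrm{proper\ power}}|x^m(w)|\leq Cm^5\rho^m .
\]
\end{lemma}

\begin{proof}
Let $x$ be supported in the ball $B$ of radius $R\geq1$. The operator $A$ on $\ell^2(F_r)$ with matrix $A(g,g')=x(g^{-1}g')$ has norm $\rho$. Let $P$ be the projection onto $\ell^2(F_r\setminus B)$, and set
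\[
\theta_i(g)=\sum_{b,b'\in B}\Bigl(|(PA)^i(g^{-1}b,b')|+|A^i(g^{-1}b,b')|\Bigr).
\]
Then $\|\theta_i\|_\infty\leq\|\theta_i\|_2\leq2(\#B)^2\rho^i$.

Let $w=g_1\cdots g_5$ be a product without cancellation, where trivial factors are allowed. Put $p_j=g_1\cdots g_j$ and $p_0=1$. The number $x^m(w)=A^m(1,w)$ is a sum over paths from $1$ to $w$ with steps of length at most $R$. Since the Cayley graph is a tree, every such path from $p_{j-1}B$ to $w$ meets $p_jB$. Cut a path at its first visit to $p_1B$, then at its first visit to $p_2B$ from that moment on, and so on up to $p_4B$. Translating the $j$-th piece by $p_j^{-1}$, we obtain
\[
|x^m(w)|\leq\sum_{i_1+\cdots+i_5=m}\theta_{i_1}(g_1)\cdots\theta_{i_5}(g_5).
\]
A non-trivial proper power of length at most $Rm$ can be written without cancellation as $g\cdot v\cdot v\cdot v^{s-2}\cdot g^{-1}$, where $2\leq s\leq Rm$. Bound the fourth factor by $\|\theta_{i_4}\|_\infty$, and apply the Cauchy--Schwarz inequality to the sums over $g$ and over $v$. For fixed $s,i_1,\ldots,i_5$, the result is $O(\rho^m)$, and there are $O(m^5)$ choices of these. Finally, $|x^m(1)|\leq\rho^m$.
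\end{proof}

\begin{proof}[Proof of Theorem~$\ref{theorem=Criterion}$]
To prove $(i)$, we may pass to $x^*x$ and rescale. So assume that $x$ is self-adjoint and $\|x\|_{\ell^1}\leq1$. Set $\rho=\|\lambda(x)\|$. We may also assume that $\rho+\varepsilon\leq1$. Extend $\nu_j$ linearly to $\C[F_r]$. For a polynomial $h$, write $\nu_j[h]=\nu_j(h(x))$ and $\|h\|=\max_{[-1,1]}|h|$.

Let $\deg h\leq D$. The coefficients of $h$ in the basis of Chebyshev polynomials $T_i$ have absolute value at most $2\|h\|$. The recurrence for $T_i$ gives $\|T_i(x)\|_{\ell^1}\leq3^i$. Hence $\|h(x)\|_{\ell^1}\leq3^{D+1}\|h\|$, and hypothesis $(1)$ yields
\[
\Bigl|\E\Tr h(\pi_n(x))-\sum_{j=-\alpha}^{J-1}\nu_j[h]\,q^{-nj}\Bigr|\leq C_J\,4^Dq^{-nJ}\|h\| \tag{$\dagger$}
\]
whenever $n$ is large and $D\leq n^{4/3}$. Here and below, constants may depend on $x$.

\smallskip
\underline{Step 1: interpolation.}\ We claim that for every $j$ and every $\delta>0$,
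\[
|\nu_j[h]|\leq C_{j,\delta}\,e^{\delta D}\|h\|\qquad(\deg h\leq D). \tag{$\ddagger$}
\]
It suffices to treat large $D$. Take $J>\max\{j,0\}$, and put $n_1=\lceil2D/J\rceil$. For $n\geq n_1$ we have $4^Dq^{-nJ}\leq1$. Also, $|\E\Tr h(\pi_n(x))|\leq q^{\alpha n}\|h\|$. So by $(\dagger)$, the polynomial
\[
\Psi(z)=\sum_{i=-\alpha}^{J-1}\nu_i[h]\,(q^{-n_1}z)^{i+\alpha}
\]
has absolute value at most $(1+C_J)\|h\|$ at each of the points $1,q^{-1},q^{-2},\ldots$. Its degree is less than $J+\alpha$. By Lagrange interpolation at the first $J+\alpha$ of these points, its coefficients have absolute value at most $C'_J\|h\|$. Thus $|\nu_j[h]|\leq C_J'q^{n_1(j+\alpha)}\|h\|$. Taking $J$ large proves $(\ddagger)$.

\smallskip
\underline{Step 2: a contour formula.}\ For $z\in\C\setminus[-1,1]$, write $z=(\zeta+\zeta^{-1})/2$ with $|\zeta|>1$. For $t\in[-1,1]$, we have the classical expansion
\[
\frac1{z-t}=\frac{2}{\zeta-\zeta^{-1}}\Bigl(1+2\sum_{i\geq1}\zeta^{-i}T_i(t)\Bigr).
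\]
Let $G_j(z)$ be obtained by applying $\nu_j[\,\cdot\,]$ to the right hand side term by term. By $(\ddagger)$, this defines a holomorphic function on $\C\setminus[-1,1]$ that vanishes at infinity. Cauchy's formula and the uniqueness of Chebyshev expansions show that, for every polynomial $h$,
\[
\nu_j[h]=\frac1{2\pi\sqrt{-1}}\oint_{|z|=2}h(z)G_j(z)\,dz .
\]
In particular, the Laurent series of $G_j$ at infinity is $\sum_{m\geq0}\nu_j(x^m)z^{-m-1}$. If $j\leq0$, this series converges for $|z|>\rho$, by hypothesis $(2)$ and Lemma~\ref{lemma=Powers}. Then $G_j$ extends holomorphically to $\C\setminus[-\rho,\rho]$, and the contour may be moved into any neighborhood of $[-\rho,\rho]$.

\smallskip
\underline{Step 3: a test polynomial.}\ Choose $\beta$ with $\rho^2<\beta<(\rho+\varepsilon)^2$, and let
\[
h_m(t)=\sum_{\beta m\leq i\leq m}\binom mi t^{2i}(1-t^2)^{m-i}.
\]
On $[-1,1]$ this is a binomial tail probability. So $0\leq h_m\leq1$ there, and for large $m$ we have $h_m(t)\geq1/2$ whenever $\rho+\varepsilon\leq|t|\leq1$. For every $\theta>1$ and $z\in\C$,
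\[
|h_m(z)|\leq\Bigl(\theta^{-\beta}\bigl(\theta|z|^2+|1-z^2|\bigr)\Bigr)^m .
\]
On $[-\rho,\rho]$, the base of this power is at most $\theta^{-\beta}(1+(\theta-1)\rho^2)$. This is less than $1$ for $\theta$ close to $1$. By continuity, there is $0<\kappa<1$ such that $|h_m|\leq\kappa^m$ on a fixed complex neighborhood of $[-\rho,\rho]$. By Step 2, $\nu_j[h_m]=O(\kappa^m)$ for $j\leq0$.

Choose an integer $K$ with $\kappa^K\leq q^{-\alpha-1}$. Apply $(\dagger)$ to $h=h_{Kn}$, with $D=2Kn$ and $J=4K+1$. The terms with $j\leq0$ and the error term are $O(q^{-n})$. By $(\ddagger)$, each term with $1\leq j<J$ is at most $q^{-n+o(n)}$. Therefore
\[
\Prob\bigl(\|\pi_n(x)\|\geq\rho+\varepsilon\bigr)\leq2\,\E\Tr h_{Kn}(\pi_n(x))\leq q^{-n+o(n)} .
\]
This proves $(i)$.

To prove $(ii)$, apply $(i)$ and the Borel--Cantelli lemma to the countably many $x$ with coefficients in $\mathbb Q(\sqrt{-1})$. By $\ell^1$-approximation, almost surely $\limsup_n\|\pi_n(x)\|\leq\|\lambda(x)\|$ for all $x\in\C[F_r]$. On this event, for every non-principal ultrafilter $\mathcal U$, the map $x\mapsto\lim_{\mathcal U}\|\pi_n(x)\|$ extends to a non-zero $C^*$-seminorm on the reduced $C^*$-algebra of $F_r$. This algebra is simple, by Powers' theorem \cite{Powers}. So the seminorm equals the norm. As $\mathcal U$ is arbitrary, $\|\pi_n(x)\|\to\|\lambda(x)\|$.
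\end{proof}

\section{Remarks}\label{section=Remarks}

\begin{remark}\label{remark=Rounds}
A single round does not suffice. Indeed, $H_g^{-1}H_f(u,v)=(u+f(v)-g(v),v)$, and the order of this map divides the characteristic of $\F$. The use of three rounds enters the proof only through Lemma~\ref{lemma=Labels}.
\end{remark}

\begin{remark}\label{remark=WhyQuadratic}
The assumption $d\geq2$ is used in Lemma~\ref{lemma=Rank} and in the application of Lemma~\ref{lemma=Long}. A linear map is determined by $n$ of its values, whereas Step 3 of Section~\ref{section=Criterion} uses words of length $Kn$ for a large constant $K$. For a quadratic map, the corresponding threshold has order $n^2$, which leaves enough room. We do not know whether hypothesis $(1)$ of Theorem~\ref{theorem=Criterion} holds for random elements of $\mathrm{GL}(n,\F)$ acting on non-zero vectors.
\end{remark}

\begin{remark}\label{remark=Ladder}
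The hypothesis $\#S\leq\dim\langle S\rangle+c$ cannot be dropped from Lemma~\ref{lemma=Long}. Let $S$ consist of independent vectors $u,v_1,\ldots,v_{2n}$ together with the sums $u+v_i$. The tensor
\[
(u+v)\otimes(u+v)-u\otimes u-v\otimes v
\]
is linear in $v$. So every linear relation among the $\phi(v_i)$ produces a quadratic relation on $\phi(S)$, and some such relation has at least $n$ terms. The count of free times in Section~\ref{section=TheProof} is what rules out these configurations along trajectories.
\end{remark}

\begin{thebibliography}{MPvH}

\bibitem[BK]{BK} L. Bartholdi and M. Kassabov, \textit{Property (T) and many quotients}, arXiv:2308.14529.

\bibitem[BC]{BC} C. Bordenave and B. Collins, \textit{Eigenvalues of random lifts and polynomials of random permutation matrices}, Ann. of Math. (2) \textbf{190} (2019), 811--875.

\bibitem[BS]{BS} A. Broder and E. Shamir, \textit{On the second eigenvalue of random regular graphs}, Proc. 28th FOCS (1987), 286--294.

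\bibitem[Ca]{Cameron} P. J. Cameron, \textit{Permutation groups}, London Math. Soc. Student Texts 45, Cambridge University Press, 1999.

\bibitem[CK]{CK} P.-E. Caprace and M. Kassabov, \textit{Tame automorphism groups of polynomial rings with property (T) and infinitely many alternating group quotients}, Trans. Amer. Math. Soc. \textbf{376} (2023), 7983--8021.

\bibitem[CGTV]{CGTV} C.-F. Chen, J. Garza-Vargas, J. A. Tropp and R. van Handel, \textit{A new approach to strong convergence}, arXiv:2405.16026.

\bibitem[EJ]{EJ} S. Eberhard and U. Jezernik, \textit{Babai's conjecture for high-rank classical groups with random generators}, Invent. Math. \textbf{227} (2022), 149--210.

\bibitem[EPS]{EPS} D. Ernst-West, D. Puder and M. Seidel, \textit{Word measures on $\mathrm{GL}_N(q)$ and free group algebras}, Algebra Number Theory \textbf{18} (2024).

\bibitem[Fr]{Friedman} J. Friedman, \textit{A proof of Alon's second eigenvalue conjecture and related problems}, Mem. Amer. Math. Soc. \textbf{195} (2008), no. 910.

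\bibitem[LR]{LR} M. Luby and C. Rackoff, \textit{How to construct pseudorandom permutations from pseudorandom functions}, SIAM J. Comput. \textbf{17} (1988), 373--386.

\bibitem[Ma]{Magee} M. Magee, \textit{Strong convergence of unitary and permutation representations of discrete groups}, arXiv:2503.21619.

\bibitem[MPvH]{MPvH} M. Magee, D. Puder and R. van Handel, \textit{Strong convergence of uniformly random permutation representations of surface groups}, arXiv:2504.08988.

\bibitem[MOP]{MOP} S. Mohanty, R. O'Donnell and P. Paredes, \textit{Explicit near-Ramanujan graphs of every degree}, Proc. 52nd STOC (2020), 510--523.

\bibitem[Mo]{Morgenstern} M. Morgenstern, \textit{Existence and explicit constructions of $q+1$ regular Ramanujan graphs for every prime power $q$}, J. Combin. Theory Ser. B \textbf{62} (1994), 44--62.

\bibitem[Ni]{Nica} A. Nica, \textit{On the number of cycles of given length of a free word in several random permutations}, Random Structures Algorithms \textbf{5} (1994), 703--730.

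\bibitem[OW]{OW} R. O'Donnell and X. Wu, \textit{Explicit near-fully X-Ramanujan graphs}, Proc. 61st FOCS (2020), 1045--1056.

\bibitem[Po]{Powers} R. T. Powers, \textit{Simplicity of the $C^*$-algebra associated with the free group on two generators}, Duke Math. J. \textbf{42} (1975), 151--156.

\bibitem[VW]{VW} E. Viola and A. Wigderson, \textit{Local expanders}, Comput. Complexity \textbf{27} (2018), 225--244.

\end{thebibliography}

\end{document}
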